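\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{df}[thm]{Definition}
\newtheorem*{problem*}{Problem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Cr}{\operatorname{cr}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\hyp}{\mathrm{hyp}}

\begin{document}

\title{The size of $k$-systems of curves for large $k$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The problem of $k$-systems, which goes back to Juvan, Malni\v{c} and Mohar, asks how many non-isotopic simple closed curves fit on a surface if any two of them meet at most $k$ times. For a surface of genus $g$ with $n$ punctures and $\xi=3g-3+n\ge1$, we prove that the answer lies between $(\frac18(1+k/\xi))^\xi$ and $(C(1+k/\xi))^\xi$, where $C$ is an absolute constant. On a fixed surface its order is therefore $k^{3g-3+n}$. We also obtain a sharp crossing number inequality for simple closed curves.
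\end{abstract}

\tableofcontents

\section{Introduction}

Systems of curves with few intersections were introduced by Juvan, Malni\v{c} and Mohar \cite{JMM}. Let $S$ be a connected oriented surface of genus $g$ with $n$ punctures, and assume that its \emph{complexity}
$$\xi=3g-3+n$$
is at least $1$. A \emph{curve} is an isotopy class of simple closed curves on $S$ that bound neither a disc nor a once-punctured disc. Write $\Int(\gamma,\delta)$ for the geometric intersection number. A set $\Gamma$ of curves is a \emph{$k$-system} if $\Int(\gamma,\delta)\le k$ for all $\gamma,\delta\in\Gamma$. By \cite{JMM}, the largest size $N_k(S)$ of a $k$-system is finite. This raises the following problem, whose case $k=1$ is a question of Farb and Leininger, see \cite{MRT}.

\begin{problem*}
Determine the order of growth of $N_k(S)$ in terms of $k$ and $S$.
\end{problem*}

Most of the progress concerns fixed $k$. Polynomial upper bounds in $\xi$ were found by Przytycki \cite{P} and improved by Aougab, Biringer and Gaster \cite{ABG}. Greene \cite{Gr} showed that on closed surfaces $N_k(S)$ grows like $g^{k+1}$ up to a factor $\log g$, and Aougab and Gaster \cite{AG25} removed this factor for $k=1$. For growing $k$, the torus is well understood: the answer is asymptotic to $k$ by an argument of Agol, refined in \cite{AG23}, and it was determined exactly in \cite{BFKKS}. This also covers the two surfaces with $\xi=1$. For a fixed surface with $\xi\ge2$, the counts of simple geodesics by Rivin \cite{Ri} and Mirzakhani \cite{Mi} give $N_k(S)\ge c_Sk^\xi$, while the upper bounds of \cite{JMM,A} grow faster. We are not aware of an earlier matching upper bound, nor of one that is sharp when $k$ and $S$ vary together. A related question concerns the total number of crossings
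$$\Cr(\Gamma)=\sum_{\{\gamma,\delta\}\subset\Gamma}\Int(\gamma,\delta).$$
When self-intersections are allowed and counted, Hubard, de Mesmay and Parlier \cite{HMP} proved that its minimum over $m$ closed curves on a fixed surface has order $(m\log m)^2$. This answered questions of Pach, Tardos and T\'oth \cite{PTT}.

Our approach comes from the work of Fu and Geng \cite{FG} on the denominator conjecture for surface cluster algebras. They recover a multiset of compatible arcs from its intersection vector with a triangulation in two steps. Linear equations in each triangle determine the arc segments, and the segments can be glued in only one way. This is a form of the classical theory of normal coordinates. We use the two steps as an encoding, with a triangulation adapted to the given set of curves. Such a triangulation needs many auxiliary vertices, so it has too many coordinates, and their redundancy has to be measured exactly.

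This paper solves the Problem for every fixed surface, and up to a factor $C^\xi$ for all surfaces and all $k$ at once. The first step is a count of systems of disjoint arcs in a triangulated surface $Y$. Let $|A|$ be the least number of segments into which the triangulation cuts a system $A$. Let $d(Y)$ be the sum of $6g_j-6+2b_j$ over the components of $Y$, where $g_j$ is the genus and $b_j$ is the number of boundary circles.

\begin{thm}[Theorem \ref{t:systems}]
Let $Y$ be a compact oriented surface whose components have negative Euler characteristic, triangulated with $f$ triangles. Prescribe the number of endpoints on each boundary circle. Then the systems $A$ with these numbers of endpoints satisfy
$$\sum_A e^{-\beta|A|}\le 24^{3f}\beta^{-d(Y)}\qquad(0<\beta\le1).$$
\end{thm}

The exponent of $\beta$ does not depend on the triangulation. This leads to our main result.

\begin{thm}[Theorem \ref{t:main}]\label{t:intro}
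There is an absolute constant $C$ such that the following hold for every surface $S$ of complexity $\xi\ge1$.
\begin{itemize}
\item[(1)] For every integer $k\ge0$,
$$\frac18\Big(1+\frac k\xi\Big)\le N_k(S)^{1/\xi}\le C\Big(1+\frac k\xi\Big).$$
\item[(2)] For every integer $m\ge(2C)^\xi$,
$$\frac{1}{2C}\,\xi\, m^{2+1/\xi}\le\min_{|\Gamma|=m}\Cr(\Gamma)\le4\,\xi\, m^{2+1/\xi}.$$
\end{itemize}
\end{thm}

In particular, $N_k(S)$ has order $k^{3g-3+n}$ on a fixed surface, and $\log N_k(S)\sim\xi\log(k/\xi)$ whenever $k/\xi\to\infty$. Corollary \ref{c:drawings} gives the analogue for drawings of multigraphs in the plane. For $k$ much smaller than $\xi$, part (1) gives only an exponential upper bound, and it does not improve on \cite{P,Gr,AG25}.

Some ingredients are borrowed. Conformal geometry was used to turn few crossings into short total length in \cite{AS,AGPS,HMP}. The weights that we put on collars follow Minsky's estimates of extremal length \cite{Min}. The Euler characteristic computation in Lemma \ref{l:dimension} is modelled on the usual one for train tracks \cite{PH}. The new part is the uniform count in Theorems \ref{t:systems} and \ref{t:curves}.

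Section \ref{s:surfaces} constructs large $k$-systems and attaches a hyperbolic metric to any finite set of curves. Section \ref{s:systems} counts systems of arcs by their intersection vectors. Section \ref{s:curves} applies this count to the thick part of a hyperbolic surface and adds the twists in the thin part. Theorem \ref{t:intro} is deduced in Section \ref{s:main}.

\section{Surfaces and curves}\label{s:surfaces}

\subsection{Notation}
The letters $C_1,C_2,\dots$ denote absolute constants, and \emph{bounded} means bounded by an absolute constant. Recall that $|\chi(S)|\le2\xi$, that a pants decomposition of $S$ has $\xi$ curves, and that no set of disjoint curves is larger.

A \emph{hyperbolic metric} is always complete and of finite area, so its area is at most $4\pi\xi$. For a conformal metric $\rho$ with Borel density, $\ell_\rho(\gamma)$ is the infimum of the $\rho$-lengths of the smooth closed paths freely homotopic to $\gamma$. For the hyperbolic metric we write $\ell_\hyp(\gamma)$.

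\subsection{Curves obtained by twisting}
We use the following part of the Dehn--Thurston classification \cite[\S1.2]{PH}. Suppose that a simple closed curve $\delta$ meets every curve of a pants decomposition, and meets every pair of pants in essential arcs. Then $\delta$ is essential, and its images under distinct products of powers of the Dehn twists about the pants curves are distinct.

\begin{lem}\label{l:lower}
For every integer $h\ge0$, the surface $S$ carries an $8h$-system with $\binom{h+\xi}{\xi}\ge(1+h/\xi)^\xi$ curves.
\end{lem}

\begin{proof}
Fix a pants decomposition $P_1,\dots,P_\xi$. In each pair of pants draw disjoint essential arcs with two endpoints on each boundary circle. If the pair of pants has three boundary circles, take one arc between any two of them. If it has two circles and a puncture, take two parallel arcs joining the circles. If it has one circle and two punctures, take one arc separating the punctures.

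Glue these arcs along the $P_i$ so that the number of components is least. If the two points on some $P_i$ belonged to different components, shifting the gluing along $P_i$ by one step would merge these components. So each $P_i$ meets only one component. Any two boundary circles of a pair of pants are joined by one of our arcs, and $S$ is connected. Hence we obtain a single curve $\delta$, which meets each $P_i$ twice.

Let $D_i$ be the Dehn twist about $P_i$. Consider the curves $\delta_a=D_1^{a_1}\cdots D_\xi^{a_\xi}(\delta)$ with $a\in\Z_{\ge0}^\xi$ and $\sum a_i\le h$. They are distinct, and there are $\binom{h+\xi}{\xi}$ of them. Twisting a parallel copy of $\delta$ in thin annuli around the $P_i$ shows that
$$\Int(\delta_a,\delta_{a'})\le4\sum_i|a_i-a_i'|\le8h.\qedhere$$
\end{proof}

\subsection{Collars}\label{ss:collars}
Fix a hyperbolic metric on $S$. Let $\alpha_1,\dots,\alpha_s$ be the simple closed geodesics of length at most $1/2$, and let $l_i$ be the length of $\alpha_i$. Define $w_i$ by $\sinh w_i\,\sinh(l_i/2)=1$. We use the collar theorem \cite[Theorems 4.1.1, 4.1.6 and 4.4.6]{Bu} in the following form.
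\begin{itemize}
\item[($\mathbf{H1}$)] The open $w_i$-neighbourhoods $K_i$ of the $\alpha_i$, and the open cusp neighbourhoods bounded by horocycles of length $2$, are embedded and pairwise disjoint. In particular $s\le\xi$. On $K_i$ the metric is
$$dr^2+l_i^2\cosh^2r\,d\varphi^2,\qquad |r|<w_i,\quad\varphi\in\R/\Z.$$
\item[($\mathbf{H2}$)] Remove from $S$ the open parts of these collars and cusps that are bounded by equidistant circles and horocycles of length $1$. The remaining compact surface $Y$ is called the \emph{thick part}. The injectivity radius of $S$ at every point of $Y$ is at least an absolute constant $\varepsilon_0>0$.
\end{itemize}
The two boundary circles of $K_i$ have length $l_i\coth(l_i/2)\ge2$, and the modulus of $K_i$ is
$$M_i=\int_{-w_i}^{w_i}\frac{dr}{l_i\cosh r}\ge1.$$
Let $\widetilde Y$ be the preimage of $Y$ in the universal cover $\HH$. The components of $\HH\setminus\widetilde Y$ are convex and unbounded. Each lies at distance at least $\log2$ from the boundary of the lifted collar or cusp that contains it. Hence any two of them are at distance more than $1$.

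Orient the $\alpha_i$. For a lift $\tilde\alpha$ of $\alpha_i$, the coordinate $\varphi$ extends to a function $\HH\to\R$. It is the position of the orthogonal projection to $\tilde\alpha$, divided by $l_i$.

\begin{lem}\label{l:collar}
Let $\eta\ne\tilde\alpha$ be a lift of a simple closed geodesic that does not cross $\tilde\alpha$. Then $\varphi(\eta)$ is an interval of length at most $1$, and $\eta$ misses the lift of $K_i$ around $\tilde\alpha$. Moreover, simple closed geodesics miss the cusp neighbourhoods of $(\mathbf{H1})$.
\end{lem}

\begin{proof}
If $\varphi(\eta)$ were longer than $1$, then $\eta$ would cross its image under the deck transformation $\varphi\mapsto\varphi+1$. If $\eta$ is at distance $d$ from $\tilde\alpha$, the length $p$ of its projection satisfies $\sinh d\,\sinh(p/2)=1$. So $p\le l_i$ gives $d\ge w_i$.

For a cusp, use the upper half-plane with the deck transformation $z\mapsto z+1$. A lift of a simple closed geodesic is a semicircle of diameter at most $1$, so it misses $\{\operatorname{Im}z>1/2\}$.
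\end{proof}

\subsection{A metric adapted to a set of curves}
\begin{lem}\label{l:conformal}
Let $\Gamma$ be a finite set of curves. There is a hyperbolic metric on $S$ such that every metric $\rho$ conformal to it satisfies
$$\sum_{\gamma\in\Gamma}\ell_\rho(\gamma)\le2\sqrt{(\Cr(\Gamma)+1)\area(\rho)}.$$
\end{lem}

\begin{proof}
Draw the curves with $\Cr(\Gamma)$ transverse crossings and no triple points. Give a regular neighbourhood $U$ of their union a flat metric as follows. Use a unit square for each crossing, and a rectangle of width $1$ and length $\epsilon$ for each piece of a curve between consecutive crossings. For a curve without crossings, use a cylinder of width $1$ and circumference $\epsilon$. If $\epsilon$ is small, $U$ has area at most $\Cr(\Gamma)+1$. Each $\gamma\in\Gamma$ is the core of a flat cylinder $U_\gamma\subset U$ of width $1$, and a point of $U$ lies in at most two of these cylinders.

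Extend the flat metric to a smooth Riemannian metric on the closed surface obtained by filling in the punctures. By uniformization, its restriction to $S$ is conformal to a hyperbolic metric.

Write $\rho$ as $\lambda$ times the flat metric on $U$. Averaging over the closed circles of $U_\gamma$ gives $\ell_\rho(\gamma)\le\int_{U_\gamma}\lambda$. Hence, by the Cauchy--Schwarz inequality,
$$\sum_{\gamma\in\Gamma}\ell_\rho(\gamma)\le2\int_U\lambda\le2\sqrt{(\Cr(\Gamma)+1)\area(\rho)}.\qedhere$$
\end{proof}

\section{Systems of arcs counted by their intersection vectors}\label{s:systems}

In this section $Y$ is any compact oriented surface whose components have negative Euler characteristic. It has $b\ge0$ boundary circles. Let $F$ be the closed surface obtained by attaching a disc, called a \emph{cap}, to each of them. Then
$$d(Y)=2b-3\chi(F).$$
Let $\TT$ be a decomposition of $Y$ into $f$ triangles glued along their sides. Its vertices are auxiliary: isotopies are allowed to cross them.

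\subsection{Arc segments and intersection vectors}
\begin{df}
A \emph{system} in $Y$ is either one simple closed curve that is not null-homotopic, or a non-empty finite family of disjoint properly embedded arcs, none of which cuts off a disc. Parallel arcs are allowed. Systems are taken up to isotopy, and endpoints may slide along $\partial Y$.

The \emph{boundary vector} of a system lists its numbers of endpoints on the boundary circles. Its \emph{weight} $|A|$ is the least number of segments into which $\TT$ cuts a representative of $A$ that is transverse to $\TT$.
\end{df}

A properly embedded compact $1$-manifold $Q\subset Y$ transverse to $\TT$ is \emph{normal} if each of its segments joins two different sides of a triangle. Such a segment cuts off one of the $3f$ corners of $\TT$. Let $y_c(Q)$ be the number of segments that cut off the corner $c$, and let $x_e(Q)$ be the number of points of $Q$ on the edge $e$. We call $x(Q)$ the \emph{intersection vector} of $Q$.

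The next lemma is classical. It is the two-step reconstruction of \cite[Sections 2 and 3]{FG} in the form that we need.

\begin{lem}\label{l:normal}
\begin{itemize}
\item[(1)] For a normal $Q$, the vectors $x(Q)$ and $y(Q)$ determine each other, and they determine $Q$ up to isotopy.
\item[(2)] A non-negative integer vector $y$ comes from a normal $Q$ if and only if it gives the same number of endpoints on the two sides of every interior edge.
\item[(3)] Every system $A$ has a normal representative with $|A|$ segments.
\end{itemize}
\end{lem}

\begin{proof}
Let a triangle have sides $e_1,e_2,e_3$ and opposite corners $c_1,c_2,c_3$. Then $x_{e_1}=y_{c_2}+y_{c_3}$ and $2y_{c_1}=x_{e_2}+x_{e_3}-x_{e_1}$, and similarly for the other indices. Given $y$, there is only one way to draw the segments disjointly in each triangle. There is only one way to join them across an edge without crossings. This proves (1) and (2).

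For (3), take a representative with $|A|$ segments. Suppose that a segment has both ends on the same side of a triangle, and take an innermost one. If this side lies in $\partial Y$, the segment is an arc that cuts off a disc. Otherwise we can push it across the side and obtain fewer segments. Both are impossible.
\end{proof}

We fix one representative as in (3) for each system $A$, and denote its vector by $y(A)$. Thus $\|y(A)\|_1=|A|$.

\subsection{The graph of a support}\label{ss:graph}
Until Section \ref{ss:count}, fix a boundary vector $\nu$ and a set $Z$ of corners. We assume that $Z$ is the support of $y(A)$ for at least one system $A$ with boundary vector $\nu$.

We define a graph $\tau\subset F$. It has an \emph{edge node} at the midpoint of every interior edge met by $A$. It has a \emph{cap node} at the centre of the cap of every boundary circle met by $A$. Each corner $c\in Z$ gives a \emph{branch}, which runs parallel to the segments that cut off $c$. An end on an interior edge goes to the node on that edge. An end on $\partial Y$ is continued radially to the cap node.

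The vectors $y\in\R^Z$ of the systems with support $Z$ and boundary vector $\nu$ satisfy one equation for each node:
\begin{itemize}
\item[($\mathbf{E1}$)] at an edge node, the sums of $y$ over the branch ends on the two sides of the edge are equal;
\item[($\mathbf{E2}$)] at a cap node, the sum of $y$ over all branch ends is the corresponding entry of $\nu$.
\end{itemize}
Let $W\subset\R^Z$ be the solution space of the associated homogeneous equations.

An angle between consecutive branch ends at a node is a \emph{cusp} if the node is a cap node, or if the two ends lie on the same side of the edge. So exactly two angles at each edge node are not cusps. A \emph{region} is a component $R$ of $F\setminus\tau$. It is bounded by closed \emph{boundary walks} in $\tau$, and the cusps divide these walks into \emph{sides}. Let $c(R)$ be the number of cusps of $R$, and let $p(R)$ be the number of caps contained in $R$. A disc region with $p(R)=0$ is a \emph{monogon} if $c(R)=1$ and a \emph{bigon} if $c(R)=2$.

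Let $Q$ be normal with support $Z$. Along each branch, its segments form a band, and each border of the band is an \emph{outer segment} facing a region. At an angle that is not a cusp, the two outer segments end at the same point of the edge, namely the point of $Q$ closest to one end of the edge. At a cusp they end at neighbouring points of the edge or of the boundary circle. Hence the outer segments along a side form a subarc of $Q$. Along a boundary walk without cusps, they form a closed component of $Q$.

\begin{lem}\label{l:regions}
\begin{itemize}
\item[(1)] No region is a monogon.
\item[(2)] If some boundary walk has no cusp, then every system $A$ with support $Z$ has $y_c(A)\le2$ for all $c$.
\end{itemize}
\end{lem}

\begin{proof}
(1) Take the fixed representative $Q$ of a system with support $Z$. The side of a monogon gives a subarc $\sigma$ of $Q$. If the cusp is at a cap node, then $\sigma$ is an arc of $Q$ that cuts off a disc, which is excluded. Otherwise $\sigma$ and an interval of an interior edge bound a disc in $Y$ whose interior misses $Q$. Pushing $\sigma$ across this disc lowers the number of segments, contrary to the choice of $Q$.

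(2) The system has a closed component that follows the walk, so it is equal to this component. A boundary walk runs along each branch at most twice.
\end{proof}

\subsection{Local equivalence via bigons}
In this subsection, assume that every boundary walk has a cusp. For a side $\sigma$, let $[\sigma]\in\Z^Z$ count its passages along the branches. For a bigon $R$ with sides $\sigma,\sigma'$, put
$$\kappa_R=[\sigma']-[\sigma].$$
The two sides start at a common cusp and end at a common cusp, so $\kappa_R\in W$. Every branch has two borders, so
\begin{equation}\label{e:kappa}
\sum_R\|\kappa_R\|_1\le2|Z|.
\end{equation}
Let $r$ be the number of bigons.

\begin{lem}\label{l:dimension}
The vectors $\kappa_R$ are linearly independent, and $\dim W\le d(Y)+r$.
\end{lem}

\begin{proof}
Let $v$ and $b'$ be the numbers of edge nodes and cap nodes. Counting angles and computing the Euler characteristic gives
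\begin{equation}\label{e:euler}
\sum_Rc(R)=2|Z|-2v,\qquad\chi(F)=v+b'-|Z|+\sum_R\chi(R).
\end{equation}
These identities also hold on each component of $F$. Suppose that all regions in a component $F_0$ were bigons. Then every cap in $F_0$ would contain a node, and \eqref{e:euler} would show that $\chi(F_0)$ is the number of these caps. The corresponding component of $Y$ would have Euler characteristic $0$. Therefore
\begin{equation}\label{e:notall}
\text{every component of $F$ contains a region that is not a bigon.}
\end{equation}

Suppose that $\sum n_R\kappa_R=0$, and put $n_R=0$ for the regions that are not bigons. The coordinate of this sum at a branch is $\pm n_R\pm n_{R'}$, where $R$ and $R'$ are the regions along its two borders. Thus $|n_R|$ is constant on each component of $F$, and it vanishes by \eqref{e:notall}. This proves the first assertion.

For the second, put $\theta(R)=c(R)+2p(R)-3\chi(R)$. Since $b=b'+\sum_R p(R)$, the identities \eqref{e:euler} give
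$$|Z|-v-b'=d(Y)-\sum_R\theta(R).$$
A bigon has $\theta(R)=-1$. If $u$ is the dimension of the space of linear relations among the $v+b'$ homogeneous equations, then
$$\dim W=d(Y)+r+u-\sum_{R\text{ not a bigon}}\theta(R).$$
It remains to show that the last sum is at least $u$. Call a boundary walk \emph{even} if it has an even number of cusps.

Each equation is a sum over the branch ends at its node, with signs $\pm1$. In a relation among the equations, the two ends of each branch receive opposite coefficients. So a relation is determined on each component of $\tau$ by its coefficient at one node, and $u$ is the number of components that carry a non-zero relation. On such a component, orient every branch towards its end with positive coefficient. At an edge node, the branches enter on one side and leave on the other. At a cap node, they all enter or all leave. Along a boundary walk the orientation therefore reverses exactly at the cusps, so all boundary walks of this component are even. They do not all bound bigons, since otherwise the component and these bigons would fill a component of $F$, contrary to \eqref{e:notall}.

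Hence the regions that are not bigons have at least $u$ even boundary walks in total. We finish by showing that, for such a region $R$, the number $\theta(R)$ is at least its number of even boundary walks. If $R$ has genus $h$ and $q$ boundary walks, then
$$\theta(R)=c(R)+2p(R)+6h+3q-6.$$

\noindent\textbf{Case} 1: $q=0$. Then $R$ is a component of $F$, and $2h-2+p(R)>0$. Hence $\theta(R)\ge0$.

\noindent\textbf{Case} 2: $q=1$. If $p(R)=h=0$, then $c(R)\ge3$ by Lemma \ref{l:regions}(1). Otherwise $c(R)\ge1$ and $2p(R)+6h\ge2$. In both situations $\theta(R)\ge0$. If the walk is even, then $\theta(R)$ is odd, so $\theta(R)\ge1$.

\noindent\textbf{Case} 3: $q\ge2$. Then $\theta(R)\ge c(R)\ge q$.
\end{proof}

\begin{lem}\label{l:bigon}
Let $A$ and $A'$ be systems with support $Z$. If $y(A')-y(A)$ lies in the real span of the $\kappa_R$, then $A=A'$.
\end{lem}

\begin{proof}
First let $Q$ be normal with support $Z$ and with $y_c(Q)\ge2$ for all $c\in Z$. The two outer segments of each band are then different. So the sides $\sigma,\sigma'$ of a bigon $R$ give subarcs of $Q$ with no segment in common, and the disc between them contains no other part of $Q$. Push the first subarc across this disc until it runs parallel to the second. If a cusp is at a cap node, the endpoint slides along $\partial Y$ during the push. This isotopy changes $y(Q)$ to $y(Q)+\kappa_R$. Pushing the other subarc gives $y(Q)-\kappa_R$.

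Now write $y(A')-y(A)=\sum n_R\kappa_R$. The $n_R$ are rational, because the $\kappa_R$ are independent integer vectors. Let $q$ be a common denominator, and let $N$ be a large multiple of $q$. We pass from $Ny(A)$ to $Ny(A')$ in $N/q$ rounds. Each round adds $\sum qn_R\kappa_R$, one vector $\pm\kappa_R$ at a time.

After each round we are on the line segment between $Ny(A)$ and $Ny(A')$, where all coordinates are at least $N$. During a round, each coordinate changes by at most $2q\sum|n_R|$. So for large $N$ all coordinates stay at least $2$, and every step is an isotopy.

The vector $Ny(A)$ describes $N$ parallel copies of $A$. Hence $N$ copies of $A$ are isotopic to $N$ copies of $A'$. Every isotopy class of components thus has the same multiplicity in $A$ and in $A'$, and $A=A'$.
\end{proof}

\subsection{Counting systems}\label{ss:count}
\begin{thm}\label{t:systems}
For every boundary vector $\nu$ and every $0<\beta\le1$, the systems $A$ with boundary vector $\nu$ satisfy
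$$\sum_Ae^{-\beta|A|}\le24^{3f}\beta^{-d(Y)}.$$
\end{thm}

\begin{proof}
Let $\Sigma_Z$ be the part of the sum that comes from the systems with support $Z$. We show that
\begin{equation}\label{e:support}
\Sigma_Z\le(3e^2)^{|Z|}\beta^{-d(Y)}.
\end{equation}
Summing over all sets $Z$ of corners then proves the theorem, because $1+3e^2<24$. We may assume that some system with boundary vector $\nu$ has support $Z$.

\noindent\textbf{Case} 1: Some boundary walk of $\tau$ has no cusp. By Lemmas \ref{l:regions}(2) and \ref{l:normal}(1), there are at most $2^{|Z|}$ systems with support $Z$. Since $d(Y)\ge0$, \eqref{e:support} follows.

\noindent\textbf{Case} 2: Every boundary walk has a cusp. Let $\Lambda\subset\Z^Z$ be the set of integer solutions of $(\mathbf{E1})$ and $(\mathbf{E2})$, with negative entries allowed. A solution is determined by a fixed choice of $\dim W$ of its coordinates. Hence
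\begin{equation}\label{e:lattice}
\sum_{y\in\Lambda}e^{-\beta\|y\|_1}\le\Big(\sum_{j\in\Z}e^{-\beta|j|}\Big)^{\dim W}\le(3/\beta)^{\dim W}.
\end{equation}

Put $H=\lceil1/\beta\rceil$. To each system $A$ in our sum, attach the points
$$y(A)+\sum_Rn_R\kappa_R\in\Lambda,\qquad n_R\in\{0,1,\dots,H-1\}.$$
By Lemma \ref{l:dimension} these are $H^r$ different points. By Lemma \ref{l:bigon}, different systems give disjoint sets of points. By \eqref{e:kappa}, each of the points has norm at most $|A|+2|Z|/\beta$. So \eqref{e:lattice} gives
$$H^re^{-2|Z|}\,\Sigma_Z\le(3/\beta)^{\dim W}.$$
Now $H\ge1/\beta$, $\dim W\le|Z|$ and $\dim W-r\le d(Y)$. This proves \eqref{e:support}.
\end{proof}

\section{Curves counted by their intersection vectors and twists}\label{s:curves}

Fix a hyperbolic metric on $S$, and keep the notation of Section \ref{ss:collars}. We identify curves with simple closed geodesics. The components of the thick part $Y$ have negative Euler characteristic. Moreover, $Y$ has $n+2s$ boundary circles, and the capped surface has Euler characteristic $2-2g+2s$. Hence
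\begin{equation}\label{e:dY}
d(Y)=2\xi-2s.
\end{equation}

Let $\gamma$ be a curve different from $\alpha_1,\dots,\alpha_s$. Put
$$A(\gamma)=\gamma\cap Y,\qquad a_i(\gamma)=\Int(\gamma,\alpha_i).$$
By Lemma \ref{l:collar}, the geodesic $\gamma$ leaves $Y$ only in order to cross some $\alpha_i$. A lift of an arc of $A(\gamma)$ joins two different components of $\HH\setminus\widetilde Y$, since these components are convex. Thus $A(\gamma)$ is a system in $Y$, and each of its components has length more than $1/2$. It has $a_i(\gamma)$ endpoints on each of the two boundary circles next to $\alpha_i$, and none on the horocycles.

\subsection{Triangulation of the thick part}
\begin{lem}\label{l:triangulation}
The surface $Y$ has a triangulation with at most $C_1\xi$ triangles such that $|A(\gamma)|\le C_1\ell_\hyp(\gamma)$ for every curve $\gamma$ other than the $\alpha_i$.
\end{lem}

\begin{proof}
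Put $\varepsilon=\min(\varepsilon_0,1)/10$. Take a maximal $\varepsilon$-separated subset of $Y$, and move it slightly into general position. We obtain an $\varepsilon/2$-separated set $V\subset Y$ such that every point of $Y$ is within $2\varepsilon$ of $V$. Comparing areas shows that $|V|/\xi$ is bounded.

Consider the Voronoi cells of the preimage $\widetilde V\subset\HH$. They are convex, and we may assume that their boundaries are transverse to $\partial\widetilde Y$. The part of the cell of $v\in\widetilde V$ that lies in $\widetilde Y$ is contained in the ball of radius $2\varepsilon$ about $v$. This ball embeds in $S$ and meets at most one component of $\HH\setminus\widetilde Y$. The boundary of that component meets a geodesic at most twice. Only the points of $\widetilde V$ within $4\varepsilon$ of $v$ contribute sides to this part of the cell, and their number is bounded.

Therefore the cell meets $\widetilde Y$ in a bounded number of polygons, each with a bounded number of sides. These polygons are discs, because the cell is convex and the components of $\HH\setminus\widetilde Y$ are unbounded. They project to a decomposition of $Y$. Join an interior point of each polygon to its vertices by spokes. The result is a triangulation whose number of triangles is at most a bounded multiple of $\xi$.

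A geodesic segment of length at most $1$ in $\widetilde Y$ meets a bounded number of cells, each in a connected set. Every component of $A(\gamma)$ is longer than $1/2$. So, after a small isotopy that avoids the vertices, the number of chords into which the polygons cut $A(\gamma)$ is at most a bounded multiple of $\ell_\hyp(\gamma)$. The chords in one polygon are disjoint. They can be redrawn disjointly, with the same endpoints, so that each meets each spoke at most once. Each chord then consists of a bounded number of segments.
\end{proof}

From now on, weights are taken with respect to this triangulation.

\subsection{Twists}
Let $z$ be a point of $\gamma\cap\alpha_i$, and take lifts $\tilde\gamma$ and $\tilde\alpha$ through a common lift of $z$. Among the lifts of $\alpha_1,\dots,\alpha_s$ crossed by $\tilde\gamma$, let $\tilde\alpha^L$ and $\tilde\alpha^R$ be the neighbours of $\tilde\alpha$ on its left and on its right. Their common perpendiculars with $\tilde\alpha$ have feet on $\tilde\alpha$. Let $\varphi^L$ and $\varphi^R$ be the values of $\varphi$ at these feet. Put
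$$\tw(z)=\varphi^R-\varphi^L,\qquad t_i(\gamma)=\sum_{z\in\gamma\cap\alpha_i}\tw(z).$$
In particular, $t_i(\gamma)=0$ if $a_i(\gamma)=0$. The numbers $t_i$ are a version of the Dehn--Thurston twist coordinates.

\begin{lem}\label{l:twist}
The curve $\gamma$ is determined by $A(\gamma)$ and $t_1(\gamma),\dots,t_s(\gamma)$. For a fixed system $A(\gamma)$, each $t_i(\gamma)$ lies in a fixed coset of $\Z$ in $\R$.
\end{lem}

\begin{proof}
Fix a representative of the system, and an index $i$ with $a=a_i(\gamma)>0$. Number by $j\in\Z$, in their order along $\tilde\alpha$, the lifted arcs that end on the left border of the lifted collar. Do the same on the right.

Each lifted arc leads to the collar of another lift of one of $\alpha_1,\dots,\alpha_s$. Let $u_j$ on the left, and $v_j$ on the right, be the value of $\varphi$ at the foot of the common perpendicular from that lift to $\tilde\alpha$. Then $u_{j+a}=u_j+1$ and $v_{j+a}=v_j+1$.

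Since $\gamma$ is simple, it joins the $j$-th left arc to the $(j+q_i)$-th right arc for an integer $q_i$ independent of $j$. The system and the integers $q_i$ determine $\gamma$ up to isotopy. Finally,
$$t_i(\gamma)=\sum_{j=1}^a(v_{j+q_i}-u_j)=q_i+\sum_{j=1}^a(v_j-u_j),$$
and the last sum depends only on the fixed representative and its numbering.
\end{proof}

\subsection{Modification of the metric}
On $K_i$, let $\rho_i$ be the hyperbolic length element divided by $\sqrt{M_i}\,l_i\cosh r$. It makes $K_i$ a flat cylinder of circumference $1/\sqrt{M_i}$, height $\sqrt{M_i}$ and area $1$. Extend $\rho_i$ by zero outside $K_i$. Let $\rho$ be the conformal metric whose length element is the sum of the hyperbolic one and all the $\rho_i$. Then
\begin{equation}\label{e:area}
\area(\rho)\le2(4\pi\xi+s)\le28\xi.
\end{equation}
Put $\|\alpha_i\|=0$, and for every other curve put
$$\|\gamma\|=|A(\gamma)|+\sum_{i=1}^s\Big(\sqrt{M_i}\,a_i(\gamma)+\frac{|t_i(\gamma)|}{\sqrt{M_i}}\Big).$$

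\begin{lem}\label{l:length}
Every curve $\gamma$ satisfies $\|\gamma\|\le(C_1+8)\,\ell_\rho(\gamma)$.
\end{lem}

\begin{proof}
Since $\ell_\hyp\le\ell_\rho$, Lemma \ref{l:triangulation} bounds the term $|A(\gamma)|$. It remains to bound the sum over $i$ by $8\ell_\rho(\gamma)$, and we may assume that $\gamma$ crosses some $\alpha_i$.

Let $\gamma'$ be a closed path freely homotopic to $\gamma$, of $\rho$-length $L$. Lift it to a periodic path with the same ends at infinity as a lift $\tilde\gamma$. Let $\tilde\alpha_{(j)}$, for $j\in\Z$, be the lifts of $\alpha_1,\dots,\alpha_s$ crossed by $\tilde\gamma$, in order. The lifted path meets each of them a first time, and these times increase with $j$. Let $L_j$ be its $\rho$-length between the first visit to $\tilde\alpha_{(j-1)}$ and the first visit to $\tilde\alpha_{(j+1)}$. The sum of the $L_j$ over one period is $2L$.

Suppose that $\tilde\alpha_{(j)}$ covers $\alpha_i$, and let $z\in\gamma\cap\alpha_i$ be the corresponding crossing. By Lemma \ref{l:collar}, the geodesics $\tilde\alpha_{(j\pm1)}$ lie outside the lifted collar of $\tilde\alpha_{(j)}$, on opposite sides. Hence
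$$L_j\ge\sqrt{M_i}\ge1.$$

Now consider the function $\varphi$ attached to $\tilde\alpha_{(j)}$. Inside the lifted collar, $d\varphi$ has norm $\sqrt{M_i}$ for $\rho_i$. Outside it, $d\varphi$ has hyperbolic norm at most $1/2$. So $\varphi$ changes by at most $\sqrt{M_i}L_j$ along our subpath. By Lemma \ref{l:collar}, it varies by at most $1$ on each of $\tilde\alpha_{(j\pm1)}$. Therefore $|\tw(z)|\le\sqrt{M_i}L_j+2$, and
$$\sqrt{M_i}+\frac{|\tw(z)|}{\sqrt{M_i}}\le L_j+(L_j+2)\le4L_j.$$
Summing over one period gives the bound $8L$. Take the infimum over $\gamma'$.
\end{proof}

\subsection{Counting curves}
\begin{thm}\label{t:curves}
For every hyperbolic metric on $S$ and every $0<\beta\le1$,
$$\sum_\gamma e^{-\beta\|\gamma\|}\le C_2^{\,\xi}\,\beta^{-2\xi},$$
where $\gamma$ runs over all curves on $S$.
\end{thm}

\begin{proof}
The curves $\alpha_i$ contribute $s\le\xi$. By Lemma \ref{l:twist}, we can sum over the other curves by choosing first the vector $a=(a_1,\dots,a_s)$, then the system $A$, and finally the twists.

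Fix $a$ and $A$. If $a_i=0$, then $t_i=0$. If $a_i>0$, then $t_i$ runs through part of a coset of $\Z$, and
$$\sum_{t_i}e^{-\beta|t_i|/\sqrt{M_i}}\le\frac{2}{1-e^{-\beta/\sqrt{M_i}}}\le\frac{4\sqrt{M_i}}{\beta}.$$

The vector $a$ fixes the boundary vector of $A$. By Theorem \ref{t:systems}, Lemma \ref{l:triangulation} and \eqref{e:dY}, the sum of $e^{-\beta|A|}$ over these systems is at most
$$24^{3C_1\xi}\beta^{-(2\xi-2s)}.$$

This bound does not depend on $a$. The remaining sum over $a$ is a product over $i$, whose $i$-th factor is
$$1+\frac{4\sqrt{M_i}}{\beta}\sum_{a_i\ge1}e^{-\beta\sqrt{M_i}\,a_i}\le1+\frac4{\beta^2}\le\frac5{\beta^2}.$$
The modulus $M_i$ has cancelled. Altogether, the sum in the theorem is at most $\xi+24^{3C_1\xi}\,5^\xi\,\beta^{-2\xi}$.
\end{proof}

\section{The size of $k$-systems}\label{s:main}

\begin{lem}\label{l:crossing}
There is an absolute constant $C$ such that every set $\Gamma$ of $m\ge1$ curves on $S$ satisfies
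$$m^{1/\xi}\le C\Big(1+\frac{\Cr(\Gamma)}{\xi m^2}\Big).$$
\end{lem}

\begin{proof}
Give $S$ the hyperbolic metric of Lemma \ref{l:conformal}, and let $\rho$ be the modified metric of Section \ref{s:curves}. Let $L$ be the average of $\|\gamma\|$ over $\Gamma$. By Lemmas \ref{l:length} and \ref{l:conformal} and by \eqref{e:area},
$$L^2\le\frac{C_3\,\xi\,(\Cr(\Gamma)+1)}{m^2}.$$
By convexity of the exponential and Theorem \ref{t:curves}, for $0<\beta\le1$ we have
$$me^{-\beta L}\le\sum_{\gamma\in\Gamma}e^{-\beta\|\gamma\|}\le C_2^{\,\xi}\beta^{-2\xi}.$$
Take $\beta=\xi/(\xi+L)$. Then $\beta L\le\xi$, and
$$m^{1/\xi}\le eC_2\Big(1+\frac L\xi\Big)^2\le2eC_2\Big(1+C_3\frac{\Cr(\Gamma)+1}{\xi m^2}\Big).$$
Since $\xi m^2\ge1$, the lemma follows with $C=2eC_2(1+C_3)$.
\end{proof}

\begin{thm}\label{t:main}
Let $S$ have complexity $\xi\ge1$, and let $C$ be the constant of Lemma \ref{l:crossing}.
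\begin{itemize}
\item[(1)] For every integer $k\ge0$, we have $\frac18(1+k/\xi)\le N_k(S)^{1/\xi}\le C(1+k/\xi)$.
\item[(2)] For every integer $m\ge(2C)^\xi$, the least value of $\Cr(\Gamma)$ over sets of $m$ curves lies between $\frac1{2C}\xi m^{2+1/\xi}$ and $4\xi m^{2+1/\xi}$.
\end{itemize}
\end{thm}

\begin{proof}
(1) A $k$-system with $m$ curves has $\Cr(\Gamma)\le km^2$, so Lemma \ref{l:crossing} gives the upper bound. Lemma \ref{l:lower} with $h=\lfloor k/8\rfloor\ge(k-7)/8$ gives
$$N_k(S)^{1/\xi}\ge1+\frac{k-7}{8\xi}\ge\frac18\Big(1+\frac k\xi\Big).$$

(2) Since $C\le m^{1/\xi}/2$, Lemma \ref{l:crossing} gives $m^{1/\xi}/2\le C\Cr(\Gamma)/(\xi m^2)$. This is the lower bound. For the upper bound, take $h=\lceil\xi(m^{1/\xi}-1)\rceil$, so that $h\le\xi m^{1/\xi}$. Lemma \ref{l:lower} provides an $8h$-system with at least $m$ curves. Any $m$ of them have at most $4hm^2$ crossings.
\end{proof}

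We end with an application to the non-homotopic drawings of \cite{PTT}. Consider drawings in the plane of loopless multigraphs on $n\ge3$ vertices, with the following properties. The edges are simple arcs whose interiors avoid the vertices. No two edges are homotopic through arcs that avoid the vertices, and any two edges cross at most $k$ times. Let $E_k(n)$ be the largest possible number of edges.

\begin{cor}\label{c:drawings}
There are absolute constants $c',C'>0$ such that
$$c'\Big(1+\frac kn\Big)\le E_k(n)^{1/(n-2)}\le C'\Big(1+\frac kn\Big).$$
\end{cor}

\begin{proof}
The complement $S$ of the vertices is a sphere with $n+1$ punctures, so $\xi=n-2\ge n/3$. The boundary of a thin neighbourhood of an edge is a curve on $S$. It determines the edge up to isotopy, because the disc that it bounds in the plane contains only one class of simple arcs joining its two vertices. The curves of two edges meet at most $4k+4$ times. Hence $E_k(n)\le N_{4k+4}(S)$, and Theorem \ref{t:main}(1) gives the upper bound.

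For the lower bound, list the punctures as $q_1,\dots,q_{n+1}$, with $q_1$ and $q_{n+1}$ different from $\infty$. Take nested curves $P_1,\dots,P_{n-2}$, where $P_i$ separates $q_1,\dots,q_{i+1}$ from the other punctures. Take an edge from $q_1$ to $q_{n+1}$ that crosses each $P_i$ once. Twist it $a_i\ge0$ times about $P_i$, where $\sum a_i\le\lfloor k/2\rfloor$.

The resulting edges are pairwise non-homotopic, since the corresponding curves are distinct by the Dehn--Thurston classification. When they are drawn as geodesics, the edges given by $a$ and $a'$ cross at most $\sum|a_i-a_i'|\le k$ times. Their number is at least $(1+\lfloor k/2\rfloor/(n-2))^{n-2}$, which gives the lower bound.
\end{proof}

\end{document}
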